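\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\interior}{Int}
\def\R{\mathbb R}
\def\Si{\Sigma}
\def\G{\Gamma}
\def\M{\mathcal M}
\def\HH{\mathcal H}
\def\LL{\mathcal L}
\def\CC{\mathcal C}
\def\OO{\mathcal O}
\def\II{\mathrm{II}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Fixed topology and unbounded index]{On minimal hypersurfaces of fixed topology and unbounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
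Let $Y$ be a closed connected two-sided hypersurface in a closed manifold $M$ of dimension at least four. We prove that there is an open set of metrics on $M$, meeting every conformal class, each of which admits embedded minimal hypersurfaces isotopic to $Y$ of arbitrarily large volume and Morse index. Thus the higher dimensional form of a question of J. Pitts and J.H. Rubinstein has a negative answer, even for generic metrics.
\end{abstract}

\maketitle

\section{Introduction}

Given a closed Riemannian manifold, one would like to know how much of the geometry of an embedded minimal hypersurface is controlled by its topology. The model result is the following \cite{CS}.

\begin{thm}[Choi--Schoen (1985)]\label{choischoen}
In a closed $3$-manifold of positive Ricci curvature, the closed embedded minimal surfaces of a given topological type form a compact set in the smooth topology.
\end{thm}

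In particular these surfaces have bounded area and Morse index. There are finitely many of them if the metric is bumpy, which B. White showed to be a generic condition \cite{White}.

In the 80s, in connection with the spherical space form problem, J. Pitts and J.H. Rubinstein \cite{PR} asked whether the genus bounds the index without any curvature assumption. For special metrics it does not. Counterexamples were given by T.H. Colding and N. Hingston \cite{CH} for tori, by J. Hass, P. Norbury and J.H. Rubinstein \cite{HNR} for spheres, and by T.H. Colding and C. De Lellis \cite{CDL} for every genus. The problem therefore became one about \emph{generic} metrics (see the discussions in \cite{CH,CDL}). The recent preprint \cite{RP3} gives a residual counterexample on $\mathbb{RP}^3$.

In higher dimensions, W.Y. Hsiang \cite{Hsiang} found a sequence of embedded minimal hyperspheres in the round $\mathbb S^4$ with bounded volume and unbounded index. A. Carlotto \cite{Carlotto} produced many other metrics on $S^4$ with the same property. These are again special metrics, and they leave open the analog of the generic problem.

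\begin{question}\label{mainquestion}
Let $M$ be a closed manifold of dimension at least four. For a generic metric on $M$, do the closed embedded minimal hypersurfaces of a fixed diffeomorphism type have bounded Morse index?
\end{question}

In this paper we show that the answer is negative on every $M$, even if one fixes the isotopy class. All hypersurfaces in the statements are smooth, closed, connected and embedded, and the space of metrics carries the $C^\infty$ topology.

\begin{thm}\label{main}
Let $M$ be a closed manifold of dimension $n+1\geq4$ and let $Y\subset M$ be a two-sided hypersurface. There is an open set $\OO(Y)$ of metrics on $M$ with the following property. For each $g\in\OO(Y)$ there is $C>0$ such that, for every $k\geq1$, $(M,g)$ contains at least $2^k$ minimal hypersurfaces $\Si$ isotopic to $Y$ with
\begin{equation}\label{mainbounds}
k\leq\ind(\Si)\leq Ck\quad\text{and}\quad C^{-1}k\leq\Vol(\Si)\leq Ck .
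\end{equation}
Moreover:
\begin{enumerate}[label=\roman*)]
\item every metric on $M$ is a $C^0$ limit of metrics in $\OO(Y)$ which are conformal to it;
\item if $Y$ bounds a ball, every metric which is a Riemannian product near $Y$ is a $C^2$ limit of metrics in $\OO(Y)$.
\end{enumerate}
\end{thm}

Since $\OO(Y)$ is open, Theorem \ref{main} does not depend on which notion of genericity one adopts: no dense set of metrics satisfies an index bound. There is also no upper restriction on the dimension.

Item ii) allows us to impose curvature conditions.

\begin{coro}\label{psc}
If a closed manifold of dimension at least four admits a metric of positive scalar curvature, then it admits a nonempty open set of such metrics, each containing minimal hyperspheres of arbitrarily large volume and index.
\end{coro}

Let us compare Theorem \ref{main} with other results that hold for large sets of metrics. T.H. Colding and W.P. Minicozzi \cite{CM} found open sets of metrics on $3$-manifolds with minimal tori of unbounded area, but these tori are stable. Min-max theory produces minimal hypersurfaces of large index or large volume for generic metrics \cite{LZ,ChM}, but gives no bound on their topology.

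The closest earlier construction is that of \cite{CDL}, which builds on \cite{HNR}. There, rotationally symmetric minimal surfaces pass through a strictly stable sphere in a long chain of sheets and necks, and are found by solving an ODE. Our hypersurfaces have the same shape. The point here is that such chains exist with no symmetry, and that a single neighborhood of metrics carries chains of all lengths. Describing the sheets by Green's functions of the Jacobi operator is the linearized doubling method of N. Kapouleas; see \cite{KM}, and also \cite{KZ,ChuStern}. Stacks with many layers appear in \cite{Wiygul,CT}, and the weighted analysis on higher dimensional catenoids follows S. Fakhi and F. Pacard \cite{FP}.

\vspace{1em}
We now describe the main ideas of the proof.

Let $S$ be a strictly stable minimal hypersphere, and let $G>0$ be the Green's function of its Jacobi operator. We look for $k+1$ graphs over $S$, ordered by height, with sheets $j-1$ and $j$ joined by a catenoidal neck at a point $p_j$. If $F_j$ is the flux of this neck, then sheet $j$ is roughly the graph of
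$$F_{j+1}G(\cdot,p_{j+1})-F_jG(\cdot,p_j).$$
For $n\geq3$ a catenoid lies in a slab, and a neck spanning a gap $h$ has flux $c_nh^{n-1}$. This leads to the relation
\begin{equation}\label{heuristic}
F_j\approx c_n\big(F_{j-1}G(p_j,p_{j-1})+F_{j+1}G(p_j,p_{j+1})\big)^{n-1}.
\end{equation}
Given small values of $F_0$ and $F_{k+1}$, this system has a positive solution for every $k$. The fluxes decay doubly exponentially toward the middle of the chain.

Three difficulties remain. First, each neck must sit near a critical point of the gap between its two sheets. We arrange that $S$ is only barely stable. Then $G(x,y)$ is nearly proportional to $\varphi(x)\varphi(y)$, where $\varphi$ is the first eigenfunction, and each local minimum of $\varphi$ traps a neck regardless of where its neighbors are.

Second, the chain must be closed at both ends. We modify the metric in two thin layers so that the outermost sheets are held away from $S$. This supplies $F_0$ and $F_{k+1}$, and it lets the top sheet have the topology of $Y$.

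Third, relative errors in \eqref{heuristic} are amplified at each step, so no approximate solution is accurate uniformly in $k$. For this reason we do not prescribe the fluxes. We insert one neck at a time, and we take as unknowns only ratios between neighboring quantities. These stay in a fixed range, and the Schauder fixed point theorem applies with constants independent of $k$.

The paper is organized as follows. Section \ref{prelim} collects facts about Green's functions and catenoids. In Section \ref{statement} we state the Neck Insertion Theorem, which is proved in Sections \ref{neck1} and \ref{neck2}. In Section \ref{chains} we define the open set and construct the chains. In Section \ref{proofmain} we prove Theorem \ref{main} and Corollary \ref{psc}, and discuss what is left open.

\section{Strictly stable hypersurfaces and catenoids}\label{prelim}

Throughout the paper $n\geq3$, $\omega$ is the volume of the unit $(n-1)$-sphere, $\alpha\in(0,1)$ is fixed, and
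$$\beta=n-\tfrac{11}{4},\qquad\text{so that}\qquad 0\leq n-3<\beta<n-2 .$$

\subsection{Graphs and Green's functions}
Let $S\subset(M,g)$ be a closed connected two-sided minimal hypersurface, with Fermi coordinates $(x,t)\in S\times[-t_0,t_0]$. Our sign convention is $H=\operatorname{div}\nu$. For a small function $w$ on a domain of $S$, let $\M(w)$ be minus the mean curvature of the graph $t=w(x)$ with respect to the upward normal. Then $\M$ is a smooth map from a neighborhood of $0$ in $C^{2,\alpha}$ to $C^{0,\alpha}$, and
\begin{equation}\label{expansion}
\M(w)=Lw+O(\|w\|_{2,\alpha}^2),\qquad L=\Delta+|\II|^2+\Ric(\nu,\nu).
\end{equation}

Suppose that $S$ is strictly stable, that is, $-L>0$. Let $G>0$ be the Green's function of $-L$. For a smooth closed ball $B\subset S$, let $G_B\geq0$ be the Dirichlet Green's function on $B$. If $p\in\interior B$ and $r$ is the distance to $p$, then
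\begin{equation}\label{pole}
G_B(\cdot,p)=\frac{r^{2-n}}{(n-2)\omega}+O(r^{-\beta}).
\end{equation}
The difference $G(\cdot,p)-G_B(\cdot,p)$ is smooth and positive on $B$. Since $\beta<n-2$, a solution of $Lu=0$ in $B\setminus\{p\}$ with $u=O(r^{-\beta})$ extends smoothly across $p$. If it also vanishes on $\partial B$, then it is zero.

\begin{defi}\label{well}
A \emph{well} in $S$ is a triple of smooth closed balls $D\subset B'\subset B$, each in the interior of the next, such that $\nabla_xG(x,y)$ points strictly out of $D$ for all $x\in\partial D$ and all $y\in S\setminus\interior B$.
\end{defi}

\subsection{Producing wells}
The first lemma is a standard conformal change.

\begin{lemma}\label{conformal}
Let $S$ be a closed two-sided hypersurface in $(M,\bar g)$ and let $V\in C^\infty(S)$. There are functions $f$, vanishing on $S$ and arbitrarily small in $C^0$, such that $S$ is minimal for $e^{2f}\bar g$ with Jacobi operator $\Delta-V$. If $\bar g$ is a product near $S$, one can instead arrange that $\|f\|_{C^2}\leq C\|V\|_{C^2}$.
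\end{lemma}

\begin{proof}
Let $t$ be the signed $\bar g$-distance to $S$, and let $H_t$ be the mean curvature of its level sets. For $e^{2f}\bar g$ these have mean curvature $e^{-f}(H_t+n\partial_tf)$. Take a cutoff $\eta$ equal to $1$ near $0$, and set
\begin{equation}\label{factor}
f=\frac{\eta(t/\delta)}{n}\Big(-H_0\,t+\big(V-\partial_tH_t|_{t=0}\big)\frac{t^2}{2}\Big).
\end{equation}
The new mean curvature vanishes at $t=0$, and its $t$-derivative there is $V$. Since $f=0$ on $S$, this derivative equals $-L1$, and the induced metric is unchanged. Letting $\delta\to0$ gives the first claim. In the product case $H_t=0$, and we keep $\delta$ fixed.
\end{proof}

\begin{lemma}\label{wells}
Let $\varphi>0$ be a smooth function on $S$, and suppose that
\begin{equation}\label{potential}
L=\Delta-\frac{\Delta\varphi}{\varphi}-\epsilon,\qquad\epsilon>0 .
\end{equation}
Then $S$ is strictly stable. Let $D\subset B'\subset B$ be nested balls as above such that $\nabla\varphi$ points strictly out of $D$ along $\partial D$. For $\epsilon$ small they form a well. Moreover, if $\zeta\geq0$ is smooth and nonzero, then as $\epsilon\to0$ the solution of $-L\psi=\epsilon\zeta$ converges smoothly to a positive multiple of $\varphi$.
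\end{lemma}

\begin{proof}
Since $-L\varphi=\epsilon\varphi$ and $\varphi>0$, the first eigenvalue of $-L$ is $\epsilon$. The other eigenvalues are bounded below by a positive constant independent of $\epsilon$. Hence $\epsilon(-L)^{-1}$ converges to the orthogonal projection onto $\varphi$. By elliptic regularity
$$\epsilon\,G(x,y)\longrightarrow\varphi(x)\varphi(y)/\|\varphi\|_{L^2}^2$$
in $C^1$ away from the diagonal. Both claims follow.
\end{proof}

\subsection{The catenoid}
Let $\CC\subset\R^n\times\R=\{(y,z)\}$ be the catenoid with waist $\{|y|=1,\ z=0\}$. It lies in a slab $|z|<z_\infty$, and its ends are the graphs
\begin{equation}\label{ends}
z=\pm\Big(z_\infty-\frac{|y|^{2-n}}{n-2}+O(|y|^{4-3n})\Big).
\end{equation}
We use the unit normal $\nu=(\nu_1,\dots,\nu_n,\nu_z)$ which points up on the upper end. On both ends $\nu_i\sim-y_i|y|^{-n}$. Let $L_\CC$ be the Jacobi operator. The following fact is well known (cf. \cite{FP}).

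\begin{lemma}\label{jacobi}
A solution of $L_\CC u=0$ which tends to zero on both ends is a linear combination of $\nu_1,\dots,\nu_n$.
\end{lemma}

\begin{proof}
Decompose $u$ into spherical harmonics of degree $\ell$. For $\ell=0$ the solutions are spanned by the Jacobi fields of vertical translation and dilation. Their limits on the two ends are $(1,-1)$ and $(z_\infty,z_\infty)$, so no nonzero combination decays. For $\ell=1$ the solutions come from horizontal translations and from rotations, and the latter grow linearly. For $\ell\geq2$ a decaying radial coefficient is $O(|y|^{2-n-\ell})$. Its quotient by the positive $\ell=1$ coefficient $(1-\nu_z^2)^{1/2}$ tends to zero on both ends, and so it vanishes by the maximum principle.
\end{proof}

\section{Neck insertion: statement and outline of proof}\label{statement}

In this section and the next two, $S$ is a strictly stable minimal hypersurface and $D\subset B'\subset B$ are nested balls in $S$. We set
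$$c_n=\omega(2z_\infty)^{1-n}.$$
The next result joins two nearby graphs by a neck at a prescribed point. The only obstruction to minimality is a vector $X$, which measures the horizontal force on the neck.

\begin{thm}[Neck Insertion]\label{neck}
For every $\Lambda\geq1$ there is $h_0>0$ with the following property. Let $p\in D$ and $w_\pm\in C^{2,\alpha}(B)$. Suppose that $h:=w_+(p)-w_-(p)$ lies in $(0,h_0)$ and that
\begin{equation}\label{hyp}
\|w_\pm\|_{2,\alpha}\leq\Lambda h,\qquad w_+-w_-\geq h/\Lambda\ \text{ on }B,\qquad\M(w_\pm)=0\ \text{ on }B'.
\end{equation}
Put $F=c_nh^{n-1}$. Then there are a vector $X\in T_pS$ and an embedded $C^{2,\alpha}$ hypersurface $A\subset B\times[-t_0,t_0]$, isotopic to the two graphs joined by a vertical tube at $p$, such that:
\begin{enumerate}[label=(\alph*)]
\item Outside a compact subset of $\interior B'$, $A$ consists of the graphs of two functions $w_\pm+v_\pm$ with $\M(w_\pm+v_\pm)=\M(w_\pm)$. In $C^{2,\alpha}(B\setminus\interior B')$ we have
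$$v_\pm=\mp F\big(G_B(\cdot,p)+o(1)\big).$$
\item $X=h^{-1}\nabla(w_+-w_-)(p)+o(1)$. If $X=0$, then $A$ is minimal over $B'$.
\item $A$ lies in the region $w_--o(F)\leq t\leq w_++o(F)$.
\item $\int_A(1+|\II|^n)\leq C$. After recentering and rescaling by $2z_\infty/h$, the hypersurface $A$ converges to $\CC$ in $C^2_{loc}$ as $h\to0$.
\item $X$ and $v_\pm\in C^2(B\setminus\interior B')$ depend continuously on $(p,w_+,w_-)$, where the functions satisfying \eqref{hyp} carry the $C^2$ topology.
\end{enumerate}
\end{thm}

Here $o(\cdot)$ refers to the limit $h\to0$, and is uniform over all data satisfying \eqref{hyp}. All constants and limits are also uniform over the metrics in a small $C^6$ neighborhood of $g$ for which $S$ is minimal with the same Fermi coordinates. To see this, one lets the metric vary in the compactness arguments below.

The proof has two steps. In Section \ref{neck1} we choose coordinates in which the two graphs are horizontal, place a catenoid between them, and solve the equation modulo the horizontal translations of the catenoid. In Section \ref{neck2} we find the behavior of the solution away from the neck and compute $X$.

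\section{Neck insertion I: solving modulo translations}\label{neck1}

\subsection{The approximate solution}
Let $\rho=h/(2z_\infty)$, so that $F=\omega\rho^{n-1}$. Fix $r_0>0$ such that the geodesic ball of radius $3r_0$ about each point of $D$ is embedded and contained in $B'$. We use normal coordinates $x$ at $p$, defined by an orthonormal frame over $D$, and we let $r$ be the distance to $p$. Set
$$m=\tfrac12(w_++w_-),\qquad s=(w_+-w_-)/h,\qquad\Psi(x,\tau)=\big(x,\,m(x)+s(x)\tau\big).$$
The map $\Psi$ sends the slices $\tau=\pm h/2$ to the graphs of $w_\pm$. We have $s(p)=1$ and $s\geq1/\Lambda$, and the functions $s$ and $m/h$ are bounded in $C^{2,\alpha}(B)$. By interior estimates for $\M(w_\pm)=0$, they are bounded in $C^5$ on $\{r\leq2r_0\}$. Therefore, on $\{r\leq2r_0,\ |\tau|\leq h\}$,
\begin{equation}\label{metric}
\Psi^*g=|dx|^2+d\tau^2+O(r+h),\quad\text{and $\Psi^*g$ is bounded in $C^3$.}
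\end{equation}

Define a hypersurface $A_0$ in the $(x,\tau)$ coordinates as follows. For $r\leq r_0$ it is $\rho\,\CC$. For $r\geq3\rho$ it consists of two graphs $\tau=\pm h/2+\bar v_\pm$, where $\bar v_\pm$ is given by \eqref{ends} for $r\leq r_0$ and is cut off so as to vanish for $r\geq2r_0$. Thus
\begin{equation}\label{vbar}
|\nabla^j\bar v_\pm|\leq C_j\,\rho^{n-1}r^{2-n-j}.
\end{equation}
Let $\nu$ be the Euclidean unit normal of $A_0$, understood as $\pm\partial_\tau$ for $r\geq2r_0$. Choose a vector field $N$ along $A_0$ with $\langle N,\nu\rangle=1$ which equals $\nu$ for $r\leq2\rho$, is vertical for $r\geq3\rho$, and is interpolated in a scale invariant way.

For a small function $u$ on $A_0$, let $A_u=\{q+u(q)N(q):q\in A_0\}$. For $r\geq3\rho$, the hypersurface $\Psi(A_u)$ consists of the graphs of $w_\pm+v_\pm$, where
\begin{equation}\label{v}
v_\pm=s\,\big(\bar v_\pm+u\,\langle N,\partial_\tau\rangle\big).
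\end{equation}
Over $B'$ let $\HH(u)$ be minus the mean curvature of $\Psi(A_u)$. For $r\geq3\rho$ let
$$\HH(u)=\pm\big(\M(w_\pm+v_\pm)-\M(w_\pm)\big).$$
The two definitions agree on their overlap. We write
$$\HH(u)=\HH(0)+\LL u+Q(u),$$
where $\LL$ is the linearization at $0$.

For $q\in A_0$, consider the intrinsic ball of radius $r(q)/2$ about $q$, rescaled to unit size. Let $\|u\|_{j,\alpha;\gamma}$ be the supremum over $q$ of $r(q)^\gamma$ times the $C^{j,\alpha}$ norm of $u$ on this rescaled ball.

\begin{lemma}\label{errors}
For $h$ small the following hold.
\begin{enumerate}
\item $\|\HH(0)\|_{0,\alpha;n-1}\leq C\rho^{n-1}$.
\item On $\{r\leq r_0\}$, the operator $\LL-L_{\rho\CC}$ has coefficients of size $O(r)$, $O(1)$ and $O(r^{-1})$ in orders two, one and zero. For fixed $r_1>0$, the coefficients of $u\mapsto\LL u-L(su)$ tend to zero on $\{r\geq r_1\}$.
\item If $\|u\|_{2,\alpha;\beta}$ and $\|u'\|_{2,\alpha;\beta}$ are at most $C'\rho^{n-1}$, then
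$$\|Q(u)-Q(u')\|_{0,\alpha;\beta+2}\leq CC'\rho^{3/4}\|u-u'\|_{2,\alpha;\beta}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale by $r^{-1}$ around a point with $r\leq r_0$. Then $A_0$ has bounded geometry, and by \eqref{metric} the ambient metric is within $O(r)$ of the Euclidean one in $C^3$. This gives the first part of (2), and also (1) on $\{r\leq3\rho\}$. The second part of (2) follows from \eqref{expansion} and \eqref{v}.

On $\{3\rho\leq r\leq r_0\}$, regard $\HH$ as an operator acting on the height above the slice $\tau=\pm h/2$, and subtract the corresponding Euclidean operator. The difference vanishes when the height is zero, because the slice is minimal for both metrics. The Euclidean operator vanishes at $\bar v_\pm$. By \eqref{metric} and \eqref{vbar},
$$|\HH(0)|\leq C\big(r|\nabla^2\bar v_\pm|+|\nabla\bar v_\pm|+r^{-1}|\bar v_\pm|\big)\leq C\rho^{n-1}r^{1-n},$$
and likewise for the H\"older seminorm. For $r\geq r_0$, item (1) is immediate from \eqref{vbar}.

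For (3), at scale $r$ the rescaled function $u/r$ has $C^{2,\alpha}$ norm at most
$$C'\rho^{n-1}r^{-\beta-1}\leq C'\rho^{n-2-\beta}=C'\rho^{3/4}.$$
The rescaled operator has bounded second derivative, and (3) follows.
\end{proof}

\subsection{The linear estimate}
Fix a nonzero rotationally symmetric cutoff $\xi\geq0$ on $\CC$, supported in $\{|y|\leq2\}$. Transplant the functions $\xi_i=\xi\nu_i$, $1\leq i\leq n$, to $A_0$ by scaling.

\begin{lemma}\label{linear}
For $h$ small and $f\in C^{0,\alpha}(A_0)$, there is a unique pair $(u,\lambda)$ in $C^{2,\alpha}(A_0)\times\R^n$ with
$$\LL u=f+\rho^{-\beta-2}\sum_i\lambda_i\xi_i,\qquad u|_{\partial A_0}=0,\qquad\int_{\rho\CC}u\,\xi_i=0\ \text{ for all }i.$$
It satisfies $\|u\|_{2,\alpha;\beta}+|\lambda|\leq C\|f\|_{0,\alpha;\beta+2}$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the estimate. Suppose that it fails along a sequence with $h\to0$. By the rescaled Schauder estimates we may assume that
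$$\sup r^\beta|u|+|\lambda|=1\quad\text{and}\quad\|f\|_{0,\alpha;\beta+2}\to0 .$$
We pass to subsequences freely.

By Lemma \ref{errors}(2), the functions $\rho^\beta u(\rho\,\cdot)$ converge locally to a function $u_\infty$ on $\CC$ with
$$|u_\infty|\leq|y|^{-\beta}\quad\text{and}\quad L_\CC u_\infty=\sum_i\lambda_i^\infty\xi_i .$$
Multiply by $\nu_i$ and integrate over $\{|y|\leq R\}$. The boundary terms are $O(R^{-\beta-1})$, so $\lambda^\infty=0$. Lemma \ref{jacobi} and the orthogonality conditions then give $u_\infty=0$.

Hence there are points $q$ with $r(q)^\beta|u(q)|\geq\frac12$ and $r(q)/\rho\to\infty$. Suppose first that $r(q)\to0$. Rescaling the sheet through $q$ by $r(q)^{-1}$ produces a nonzero harmonic function on $\R^n\setminus\{0\}$ bounded by $|x|^{-\beta}$. This is impossible, since $0<\beta<n-2$.

Suppose instead that $r(q)$ stays away from zero. Then on that sheet $su$ converges to a nonzero Jacobi field on $B\setminus\{p\}$ which is $O(r^{-\beta})$ and vanishes on $\partial B$. This is impossible by strict stability.
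\end{proof}

\subsection{The nonlinear problem}
Since $\beta+2>n-1$, Lemma \ref{errors}(1) gives $\|\HH(0)\|_{0,\alpha;\beta+2}\leq C\rho^{n-1}$. By Lemmas \ref{errors}(3) and \ref{linear} and the contraction principle, there is a constant $C'$ for which the following holds when $h$ is small. There is a unique $u$ satisfying the boundary and orthogonality conditions of Lemma \ref{linear}, together with
\begin{equation}\label{solution}
\|u\|_{2,\alpha;\beta}\leq C'\rho^{n-1},\qquad\HH(u)=\sum_i\mu_i\xi_i\ \text{ for some }\mu\in\R^n .
\end{equation}
We set $A=\Psi(A_u)$.

We have $|u|\leq C\rho^{7/4}$ and $|\nabla u|+r|\nabla^2u|\leq C\rho^{3/4}$, while $A_0$ has a tubular neighborhood of width comparable to $\rho$. So $A$ is embedded, has the stated isotopy type, and converges to $\CC$ after rescaling. Also $|\II_A|\leq C(1+\rho^{n-1}r^{-n})$, whose $n$-th power has bounded integral. This proves item (d) of Theorem \ref{neck}.

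\section{Neck insertion II: the flux and the force}\label{neck2}

\subsection{Proof of (a) and (c)}
The equation in (a) holds for $r\geq3\rho$ by \eqref{solution}. By \eqref{vbar}, \eqref{v} and \eqref{solution}, the functions $v_\pm/F$ are bounded in $C^{2,\alpha}$ away from $p$. By \eqref{expansion} they satisfy $L(v_\pm/F)=O(h)$ in $C^{0,\alpha}$ there.

Consider any subsequential limit as $h\to0$. It is a Jacobi field on $B\setminus\{p\}$ which vanishes on $\partial B$. Since $s=1+O(r)$ and $\beta>n-3$, it has the form
$$\mp\frac{r^{2-n}}{(n-2)\omega}+O(r^{-\beta}).$$
By \eqref{pole} it equals $\mp G_B(\cdot,p)$. Schauder estimates applied to $v_\pm/F\pm G_B(\cdot,p)$ improve the convergence to $C^{2,\alpha}$ on each set $\{r\geq r_1\}$. This proves (a).

For $r\leq r_0$, the distance from $A_0$ to the slices $\tau=\pm h/2$ is at least $c\rho^{n-1}r^{2-n}$. On the other hand, $|u|\leq Cr^{3/4}\rho^{n-1}r^{2-n}$. So for a small fixed $r_1$, the part of $A$ with $r\leq r_1$ lies between the graphs of $w_-$ and $w_+$. For $r\geq r_1$ we have $\pm v_\pm\leq o(F)$, because $G_B\geq0$. This proves (c).

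\subsection{Proof of (b) and (e)}
Let $a=\nabla s(p)=h^{-1}\nabla(w_+-w_-)(p)$.

\begin{lemma}\label{force}
As $h\to0$,
$$\mu_i\int_\CC\xi\nu_1^2=-2z_\infty\omega\,a_i+o(1).$$
\end{lemma}

\begin{proof}
We work on $\CC_\rho=\CC\cap\{|y|\leq r_0/\rho\}$, with $(x,\tau)=\rho(y,z)$. Multiply the equation in \eqref{solution} by $\nu_i=O(|y|^{1-n})$ and integrate over $\CC_\rho$. The right side gives $\mu_i\int\xi\nu_1^2$.

The function $\hat u=\rho^{-2}u(\rho\,\cdot)$ is $O(\rho^{-1/4}|y|^{-\beta})$, with the corresponding bounds on its derivatives. By Lemma \ref{errors}(2) and (3),
$$\LL u+Q(u)=L_\CC\hat u+O\big(\rho^{3/4}|y|^{-\beta-1}\big)+O\big(\rho^{1/2}|y|^{-\beta-2}\big).$$
The last two terms contribute $O(\rho^{1/2})$ to the integral. Since $L_\CC\nu_i=0$, the first contributes only a boundary term, of size $O(\rho^{\beta+3/4})$. It remains to compute $\int_{\CC_\rho}\HH(0)\nu_i$.

By Lemma \ref{errors}(1), the integrand is bounded by $C|y|^{2-2n}$. This is integrable on $\CC$ since $n\geq3$, so we may pass to pointwise limits along subsequences. We may assume that $a$, $m(p)/\rho$ and $b:=\nabla m(p)/\rho$ converge.

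In the Fermi coordinates rescaled by $\rho^{-1}$, the hypersurface $\Psi(A_0)$ is a vertical translate of $\CC$, displaced vertically by
$$\rho\,(b\cdot y+z\,a\cdot y)+O(\rho^2)$$
on compact sets. The rescaled metric is Euclidean plus $\rho g_1+O(\rho^2)$. Here $g_1$ is the rescaled height times the constant tensor $\partial_tg(p,0)$ on $\R^n$, so $g_1$ is invariant under $y\mapsto-y$. Hence
$$\HH(0)\longrightarrow L_\CC Z+H_1,\qquad Z=(b\cdot y+z\,a\cdot y)\,\nu_z,$$
where $H_1$ is even in $y$. As $\nu_i$ is odd, $H_1\nu_i$ integrates to zero over each set $\{|y|\leq R\}$.

On the two ends $Z\sim(z_\infty a\pm b)\cdot y$ and $\nu_i\sim-y_i|y|^{-n}$. By Green's formula,
$$\lim_{R\to\infty}\int_{|y|\leq R}\nu_i\,L_\CC Z=-\omega(z_\infty a_i+b_i)-\omega(z_\infty a_i-b_i)=-2z_\infty\omega\,a_i .\qedhere$$
\end{proof}

Define $X=-(2z_\infty\omega)^{-1}\big(\int_\CC\xi\nu_1^2\big)\,\mu$. Then (b) follows from Lemma \ref{force} and \eqref{solution}.

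Finally, suppose that a sequence of data satisfying \eqref{hyp} converges in $C^2$ to data of the same kind. The corresponding pairs $(u,\mu)$ subconverge, in $C^2\times\R^n$, to a solution of \eqref{solution} for the limit data. That solution is unique, so the whole sequence converges. This proves (e) and completes the proof of Theorem \ref{neck}. \qed

\section{Chains of arbitrary length}\label{chains}

\subsection{The model metric}\label{model}
Let $\bar g$ be any metric on $M$. Choose a ball in $M$ with boundary $S$, cooriented outward. After an isotopy of $Y$ we may assume that $Y\cap S=S\setminus U$, where $U\subset S$ is a small open disk, and that the ball lies on the negative side of $Y$ where they meet. In other words, $Y$ wraps around the ball except over $U$. If $Y$ bounds a ball, we simply take $S=Y$ and $U=\varnothing$. Write $Y_+=Y$ and $Y_-=S$.

Choose three disjoint closed balls $B_1,B_2,B_3\subset S\setminus\overline U$. Choose a nonzero smooth function $\zeta\geq0$ on $S$ whose support avoids $\overline U$ and the $B_i$. Choose a positive function $\varphi$ on $M$ whose restriction to $S$ has a nondegenerate local minimum inside each $B_i$. Around these minima take nested balls $D_i\subset B_i'\subset B_i$ such that $\nabla\varphi$ points strictly out of $D_i$.

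Apply Lemma \ref{conformal} to $S$ and to $Y$, with the Jacobi operators prescribed by \eqref{potential}. We obtain conformal metrics $g_-=g$ and $g_+$, as $C^0$-close to $\bar g$ as we wish, for which $Y_\pm$ is strictly stable and minimal. By \eqref{factor}, we may assume that $g_+=g$ near the sets $B_i\times[-t_0,t_0]$.

Let $L_\pm$ be the Jacobi operator of $Y_\pm$, let $t_\pm$ be the signed $g_\pm$-distance to $Y_\pm$, and solve
$$-L_\pm\psi_\pm=\epsilon\zeta\quad\text{on }Y_\pm .$$
By Lemma \ref{wells} we can fix $\epsilon$ so small that:
\begin{itemize}
\item each $(D_i,B_i',B_i)$ is a well in $S$;
\item $\nabla\psi_\pm$ points strictly out of each $D_i$;
\item $2a_0\leq\psi_\pm\leq(2a_0)^{-1}$, where $a_0>0$ does not depend on $\epsilon$.
\end{itemize}

Let $d>0$ be small. Extend $\zeta$ constantly along the normal geodesics of $Y_\pm$, and define $f_\pm$ near $Y_\pm$ by
$$e^{2f_\pm}g=\exp\big(\mp2\epsilon d\,\zeta\,t_\pm/n\big)\,g_\pm .$$
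These functions vanish near the sets $B_i\times[-t_0,t_0]$. Consider the three layers
$$W_\pm=\{a_0d\leq\pm t_\pm\leq d/a_0\},\qquad W_0=\{|t|\leq a_0d/4\}.$$
They are pairwise disjoint for $d$ small, because $g$ and $g_+$ are $C^0$-close and any short path from $W_+$ to the ball must meet $Y$. Choose cutoffs $\eta_\pm$ with values in $[0,1]$, supported near $W_\pm$, equal to $1$ near $W_\pm$, and vanishing near the other two layers. The model metric is
\begin{equation}\label{modelmetric}
\hat g=e^{2\hat f}g,\qquad\hat f=\eta_+f_++\eta_-f_- .
\end{equation}

\subsection{Perturbing the metric}\label{perturb}
Let $\hat g'$ be a metric close to $\hat g$, where the required closeness may depend on $d$. Put
$$g'=e^{-2\hat f}\hat g',\qquad g'_\pm=e^{2f_\pm}g' .$$
Then $g'$ is close to $g$. By the implicit function theorem it has a strictly stable minimal hypersurface close to $S$. Pull back all these metrics by one diffeomorphism close to the identity, so that this hypersurface is $S$ and its Fermi coordinates are $(x,t)$. We then have:
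\begin{enumerate}[label=(P\arabic*)]
\item $\hat g'=g'$ near $W_0$, and $\hat g'=g'_\pm$ near $W_\pm$. All four metrics agree near the sets $B_i\times[-t_0,t_0]$.
\item Each $(D_i,B_i',B_i)$ is a well for $g'$, and $\nabla\psi_\pm$ still points strictly out of each $D_i$.
\item Let $\M_\pm(w)$ be minus the $g'_\pm$-mean curvature of the graph $t_\pm=w$ over $Y_\pm$. Then
$$\|\M_\pm(w)-L_\pm w\mp\epsilon d\zeta\|_{0,\alpha}\leq C(d+\|w\|_{2,\alpha})^2,$$
and the derivative of $\M_\pm$ at $w$ is within $C(d+\|w\|_{2,\alpha})$ of $L_\pm$.
\end{enumerate}
For $\hat g'=\hat g$, property (P3) follows from \eqref{expansion} and the conformal formula in the proof of Lemma \ref{conformal}. It persists under perturbations of $g'_\pm$ of size $d^2$.

From now on $\M$, $L$ and $G$ refer to $g'$. By (P1), $\M_\pm=\M$ over each $B_i$. The constants in (P3) and the strict inequalities in (P2) are uniform in $d$ and $\hat g'$.

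\subsection{The fixed point argument}
A \emph{word} of length $k$ is a sequence $i_1,\dots,i_k\in\{1,2,3\}$ with $i_j\neq i_{j+1}$ for all $j$.

\begin{prop}\label{chain}
For every sufficiently small $d$ there is a neighborhood of $\hat g$ with the following property. For every $\hat g'$ in it and every word, of any length $k\geq1$, there is an embedded $\hat g'$-minimal hypersurface $\Si$ made of $k+1$ sheets and $k$ necks. The sheets $0,\dots,k-1$ are graphical over $S$, and the sheet $k$ is graphical over $Y$. The sheets $j-1$ and $j$ are joined over $B_{i_j}$ by a neck given by Theorem \ref{neck}.
\end{prop}

\begin{proof}
No constant in this proof depends on $k$ or on the word.

\textbf{Step 1: the unknowns.} Fix cutoffs $\chi_i:S\to[0,1]$, equal to $1$ near $B_i'$ and supported in $\interior B_i$. Let $K_i$ be the closure of $\{0<\chi_i<1\}$. For $p\in D_i$ set
$$\G_p=G(\cdot,p)-\chi_iG_{B_i}(\cdot,p).$$
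This function is smooth and positive on $S$, and it equals $G(\cdot,p)$ outside $B_i$. The function $L\G_p$ is supported in $K_i$. Choose $\kappa\geq1$ such that all the functions $\G_p$ and $\psi_\pm$ are at least $1/\kappa$ and have $C^{2,\alpha}$ norm at most $\kappa$.

Let $\sigma\in(0,1)$ be a small constant to be chosen below. For $1\leq j\leq k$ the unknowns are
$$p_j\in D_{i_j},\qquad\theta_j\in[\tfrac1{2\kappa},2\kappa],\qquad e_j^\pm\in C^{0,\alpha}(S),$$
where $e_j^\pm$ is supported in $K_{i_j}$ and $\|e_j^\pm\|_{0,\alpha}\leq\sigma$. We identify each $D_i$ with a Euclidean ball and give the functions $e_j^\pm$ the $C^0$ topology. The unknowns then range over a compact convex set $\mathcal K$.

\textbf{Step 2: the fluxes.} Put $F_0=F_{k+1}=d$ and consider the system
\begin{equation}\label{fluxes}
F_j=c_n(\theta_jT_j)^{n-1},\qquad T_j:=F_{j-1}+F_{j+1},\qquad1\leq j\leq k .
\end{equation}
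Since $n-1\geq2$, for $d$ small the right side defines a contraction of $[0,d]^k$ in the maximum norm. So \eqref{fluxes} has a unique solution there, and it is continuous in $\theta$. All the $F_j$ are positive, because $F_j=0$ would force $F_{j-1}=0$ and eventually $F_0=0$. Moreover,
\begin{equation}\label{small}
F_j\leq Cd\,T_j\leq Cd^2\qquad(1\leq j\leq k).
\end{equation}

\textbf{Step 3: the sheets.} Write $\G_j=\G_{p_j}$ for $1\leq j\leq k$, and put $\G_0=\psi_-$ and $\G_{k+1}=\psi_+$. Define source terms
\begin{equation}\label{sources}
E_j^\pm=\mp F_j\,(L\G_j+e_j^\pm),
\end{equation}
which are supported in $K_{i_j}$. The operators $L$ and $L_\pm$ are invertible. Hence the equations
\begin{equation}\label{sheets}
\M_-(w_0)=E_1^-,\qquad\M(w_j)=E_j^++E_{j+1}^-\quad(0<j<k),\qquad\M_+(w_k)=E_k^+
\end{equation}
have unique small solutions. By uniqueness and compactness, these are continuous functions on $\mathcal K$ with values in $C^2$. From \eqref{expansion}, (P3) and \eqref{small} we obtain, in $C^{2,\alpha}$,
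\begin{equation}\label{w}
\begin{gathered}
w_0=-d\psi_-+O(d^2),\qquad w_k=d\psi_++O(d^2),\\
w_j=F_{j+1}\G_{j+1}-F_j\G_j+O\big((\sigma+d)(F_j+F_{j+1})\big)\quad(0<j<k).
\end{gathered}
\end{equation}
Using \eqref{small} again, for $1\leq j\leq k$ we get
\begin{equation}\label{gap}
w_j=F_{j+1}\G_{j+1}+O\big((\sigma+d)T_j\big),\qquad w_{j-1}=-F_{j-1}\G_{j-1}+O\big((\sigma+d)T_j\big).
\end{equation}
For $\sigma$ and $d$ small it follows that, wherever both functions are defined,
\begin{equation}\label{gapbound}
\frac{T_j}{2\kappa}\leq w_j-w_{j-1}\leq2\kappa T_j .
\end{equation}

Adjacent letters of the word are different. So on $B_{i_j}$, each of $\G_{j\pm1}$ is either one of $\psi_\pm$ or of the form $G(\cdot,y)$ with $y\notin B_{i_j}$. By (P2) and \eqref{gap}, we can now fix $\sigma$ so small that, for all small $d$,
\begin{equation}\label{outward}
\big\langle\nabla(w_j-w_{j-1}),\mathbf n\big\rangle\geq c\,T_j\quad\text{on }\partial D_{i_j}.
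\end{equation}
Here $\mathbf n$ is the outward unit normal and $c>0$ is a fixed constant.

\textbf{Step 4: the necks.} Let $h_j=(w_j-w_{j-1})(p_j)$, so that $0<h_j\leq4\kappa d$. By \eqref{sheets}, \eqref{gap} and \eqref{gapbound}, the data
$$p=p_j,\qquad w_+=w_j,\qquad w_-=w_{j-1}$$
satisfy \eqref{hyp} on $B_{i_j}$ with $\Lambda=4\kappa^2$. For $d$ small, Theorem \ref{neck} provides $A_j$, $X_j$ and $v_{j,\pm}$. Its error terms $o(1)$ tend to zero with $d$, uniformly in $j$ and $k$.

Write $\chi=\chi_{i_j}$ and $\tilde F_j=c_nh_j^{n-1}$. Outside $B'_{i_j}$ define
\begin{equation}\label{newsources}
\tilde E_j^\pm=\M(w_\pm)-\M(w_\pm+\chi v_{j,\pm}).
\end{equation}
By Theorem \ref{neck}(a) this function is supported in $K_{i_j}$, and we extend it by zero. By \eqref{expansion} it equals $-L(\chi v_{j,\pm})+O(h_j\tilde F_j)$. On $K_{i_j}$ we have $L(\chi G_{B_{i_j}}(\cdot,p_j))=-L\G_j$. Therefore Theorem \ref{neck}(a) gives
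$$\tilde E_j^\pm=\mp\tilde F_j\,(L\G_j+\tilde e_j^\pm),\qquad\|\tilde e_j^\pm\|_{0,\alpha}=o(1).$$
For $d$ small, $\|\tilde e_j^\pm\|_{0,\alpha}\leq\sigma$.

Let $\tilde\theta_j=h_j/T_j$, which lies in $[\frac1{2\kappa},2\kappa]$ by \eqref{gapbound}. Let $\tilde p_j$ be the point of the Euclidean ball $D_{i_j}$ nearest to $p_j-X_j$. By Theorem \ref{neck}(e), the map
$$(p,\theta,e)\longmapsto(\tilde p,\tilde\theta,\tilde e)$$
is a continuous self-map of $\mathcal K$. It has a fixed point by Schauder's theorem.

\textbf{Step 5: minimality.} Consider a fixed point. If $X_j\neq0$, then $p_j=\tilde p_j$ forces $p_j\in\partial D_{i_j}$, with $X_j$ pointing into $D_{i_j}$. This contradicts \eqref{outward} and Theorem \ref{neck}(b). So $X_j=0$, and $A_j$ is minimal over $B'_{i_j}$.

Next, $\tilde\theta_j=\theta_j$ and \eqref{fluxes} give $\tilde F_j=F_j$. Hence $\tilde E_j^\pm=E_j^\pm$. Over $B_{i_j}$ we have $\M(w_\pm)=E_j^\pm$ by \eqref{sheets}, since the other source term on each of these two sheets lies in a different ball. So \eqref{newsources} yields
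$$\M(w_\pm+\chi v_{j,\pm})=0\quad\text{on }B_{i_j}\setminus B'_{i_j}.$$

We define $\Si$ as follows. Start with the graphs of $w_0,\dots,w_k$. For each $j$, replace the graphs of $w_{j-1}$ and $w_j$ by $A_j$ over $B'_{i_j}$, and by the graphs of $w_\pm+\chi v_{j,\pm}$ over $B_{i_j}\setminus B'_{i_j}$. The result is a closed connected $C^{2,\alpha}$ hypersurface.

Over the balls $B_i$ it is minimal for $g'$. Away from these balls, \eqref{small} and \eqref{w} show that the top sheet lies in $W_+$, the bottom sheet in $W_-$, and the others in $W_0$. They are minimal there for $g'_+$, $g'_-$ and $g'$ respectively. By (P1), $\Si$ is minimal for $\hat g'$, and so it is smooth.

\textbf{Step 6: embeddedness.} Away from the balls $B_i$, the sheets are disjoint by \eqref{gapbound} and the disjointness of the layers. Over a ball $B_i$, the hypersurface $\Si$ consists of some of the graphs $w_j$, together with one embedded piece for each $j$ with $i_j=i$. By Theorem \ref{neck}(c), this piece lies in the region
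$$w_{j-1}-o(F_j)\leq t\leq w_j+o(F_j).$$
Two consecutive pieces or graphs are separated by a gap between some $w_{l-1}$ and $w_l$ with $i_l\neq i$. They can enter this gap by at most $o(F_{l-1})+o(F_{l+1})=o(T_l)$. By \eqref{gapbound} the gap has height at least $T_l/(2\kappa)$. Hence $\Si$ is embedded when $d$ is small.
\end{proof}

\section{Main theorem and applications}\label{proofmain}

\subsection{Proof of Theorem \ref{main}}
Let $\OO(Y)$ be the union of the open neighborhoods given by Proposition \ref{chain}, over all the choices made in Section \ref{model}. Fix a metric in one of these neighborhoods, and let $\Si$ be the hypersurface associated with a word of length $k$.

\textbf{Isotopy class.} The lowest sheet is a sphere which bounds a ball, and the rest of $\Si$ lies outside this ball. It is attached to the next sheet by a single vertical tube. Pushing across the ball and the tube removes the lowest sheet and its neck. After $k$ such steps only the top sheet remains. So $\Si$ is isotopic to $Y$.

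\textbf{Number.} The sheets $j-1$ and $j$ belong to the same component of $\Si\cap(B_i\times[-t_0,t_0])$ exactly when $i=i_j$. So $\Si$ determines the word, and there are $3\cdot2^{k-1}$ words of length $k$.

\textbf{Volume.} Each of the $k+1$ sheets has volume bounded above and below by positive constants. With Theorem \ref{neck}(d), this gives
$$C^{-1}k\leq\Vol(\Si)\leq\int_\Si(1+|\II|^n)\leq Ck .$$

\textbf{Index.} The catenoid $\CC$ contains a compact unstable domain, because its dilation field changes sign on each end. By Theorem \ref{neck}(d), for $d$ small each neck of $\Si$ also contains an unstable domain. These $k$ domains are disjoint, so $\ind(\Si)\geq k$.

For the upper bound we use a theorem of S.Y. Cheng and J. Tysk \cite{ChT}. It states that for $n\geq3$, a closed two-sided minimal hypersurface in a closed Riemannian $(n+1)$-manifold satisfies
$$\ind(\Si)\leq C\int_\Si(1+|\II|^n),$$
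where $C$ depends only on the ambient manifold. This proves \eqref{mainbounds}.

\textbf{Item i).} The metrics $g$ and $g_+$ are conformal to $\bar g$ and arbitrarily $C^0$-close to it. So $f_\pm$ and $\hat f$ are small in $C^0$ when $d$ is small. The claim follows from \eqref{modelmetric}.

\textbf{Item ii).} Take $S=Y$, so that $g_+=g$. Choose $\varphi$ close to $1$ in $C^4$, and then choose $\epsilon$ small. By the last sentence of Lemma \ref{conformal}, $g$ is $C^2$-close to $\bar g$. In this case $f_\pm=\mp\epsilon d\zeta t/n$. We can take $\eta_\pm=\eta(\pm t/d)$, where $\eta$ is a cutoff depending only on $a_0$. Then $\|\hat f\|_{C^2}\leq C\epsilon$, with $C$ independent of $\epsilon$ and $d$. So $\hat g$ is $C^2$-close to $\bar g$. \qed

\subsection{Positive scalar curvature}
\begin{proof}[Proof of Corollary \ref{psc}]
By the connected sum construction of M. Gromov and H.B. Lawson \cite{GL}, the manifold $M\cong M\#S^{n+1}$ has a metric of positive scalar curvature which contains a round cylinder $S^n\times I$ whose slices bound balls. Positivity of scalar curvature is an open condition in $C^2$. The claim follows from item ii) of Theorem \ref{main}.
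\end{proof}

Item ii) also applies to a convex hypersurface of $\R^{n+2}$ which contains a round cylindrical piece. Thus on $S^{n+1}$ our metrics can be taken arbitrarily $C^2$-close to one of nonnegative sectional curvature.

\subsection{What is left open?}
Our proof uses that catenoids lie in slabs, and it does not treat ambient dimension three. It also needs a stable two-sided minimal hypersurface, so none of the metrics constructed here has positive Ricci curvature. We do not know whether the following generic form of Theorem \ref{choischoen} holds.

\begin{question}
For a generic metric of positive Ricci curvature on $S^{n+1}$, $n\geq3$, do the embedded minimal hyperspheres have bounded volume?
\end{question}

\end{document}
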